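\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Communication Complexity of Convex Optimization]{Dynamic Quantization and the Communication Complexity of Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two processors each know a convex Lipschitz function on $[0,1]^n$ and want to minimize the sum with accuracy $\varepsilon$. In 1987, Tsitsiklis and Luo showed that the number of bits they must exchange is $\Omega(n\log(1/\varepsilon))$ and $O(n^2\log(1/\varepsilon)\log(n/\varepsilon))$, and left the gap open. We prove that this number is $\Theta(n^2\log(1/\varepsilon))$ for all $\varepsilon\le n^{-40}$, for deterministic as well as randomized protocols. The upper bound is obtained from dynamic quantizers whose zoom parameter is a matrix. The lower bound allows any number of rounds, and rests on an entropy argument and the smoothing property of the Radon transform.
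\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Motivation and related studies}
When the data of an optimization problem are stored at different places, communication can cost more than computation. Tsitsiklis and Luo \cite{TL} asked how many bits two processors need to exchange in order to minimize $f_1+f_2$ with accuracy $\varepsilon$, when each of them knows only one of the two convex functions. For Lipschitz functions of $n$ variables, they proved the bounds
\begin{equation}\label{eq:TL}
\Omega\big(n\log(1/\varepsilon)\big)\quad\text{and}\quad O\big(n^2\log(1/\varepsilon)\log(n/\varepsilon)\big).
\end{equation}
The upper bound comes from the center-of-gravity method, which uses $O(n\log(1/\varepsilon))$ subgradients, each sent with $O(\log(n/\varepsilon))$ bits per coordinate.

For smooth and strongly convex functions with bounded condition number, the complexity is essentially linear in $n$; see \cite{TL,AK,LKH}. Without these assumptions, the known protocols are based on cutting planes \cite{VWW,BKMS} or on interior-point methods \cite{GLPSWY}. Their cost is at least quadratic in $n$ and contains additional logarithmic factors.

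Lower bounds that point to a quadratic dependence on $n$ are available in other models. These include one-pass streaming algorithms \cite{DKS}, algorithms that use only matrix--vector products \cite{BHSW}, and algorithms whose iterates stay in prescribed linear spans \cite{AS}. There are also quadratic communication bounds for exact linear algebra over the integers \cite{CS,VWW}. Exact problems of this kind correspond to an accuracy that is exponentially small in $n$, and hence these bounds do not improve on \eqref{eq:TL}.

In control theory, a standard tool for communication constraints is the dynamic quantizer with a zoom parameter \cite{BL}. Wakaiki \cite[Section~2]{Wakaiki} has used it to stabilize infinite-dimensional systems under packet loss. The key idea there is to work in a norm adapted to the closed-loop dynamics, in which a one-step estimate loses nothing. Both ends of the channel can then update the quantization region from common information, and an induction shows that a quantizer with a fixed number of levels never saturates. Exceptional steps are tolerated as long as their number grows at most linearly in time with a small enough slope.

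\subsubsection*{Problem description}
We work in the model of \cite{TL}. Local computation is free, the number of rounds is not restricted, and only the transmitted bits are counted. Tsitsiklis and Luo left two questions about \eqref{eq:TL} open. The first is whether $\log^2(1/\varepsilon)$ can be reduced to $\log(1/\varepsilon)$, which they could do for $n=1$. The second is whether the factor $n^2$ is necessary, which they believed to be the case.

\subsubsection*{Comparisons and contributions}
We answer both questions in the affirmative. For all $n\ge2$ and $\varepsilon\le n^{-40}$, the deterministic and the randomized complexity are both
\[
\Theta\big(n^2\log(1/\varepsilon)\big).
\]
To the best of our knowledge, both bounds are new, and no lower bound of larger order than $n\log(n/\varepsilon)$ has been obtained before for unrestricted protocols in this model.

The upper bound carries the idea of \cite{Wakaiki} over to optimization. We regard an interior-point method as a closed loop and the gradients of two private barrier functions as the signals to be quantized. The adapted norms are given by the Hessians of the barriers. In contrast to \cite{Wakaiki}, they change in time and are known to only one processor. The zoom parameter is therefore a matrix, which is occasionally corrected by a rank-one term. Such lazy corrections go back to Karmarkar \cite{Karmarkar}, and their use for saving communication appears in \cite{GLPSWY}. Differential quantization of gradients and Hessians has been studied for strongly convex problems in \cite{TL,LKH,ADA}. The new point here is that, after initialization, a constant number of bits per coordinate suffices for every message, without any smoothness or conditioning assumption.

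The lower bound requires a different argument. It borrows the splitting of the inputs into public and private parts from Razborov \cite{Razborov}, the choice of a good amount of conditioning from correlation rounding \cite{RT}, and resampling given a sum from the entropy version of the Balog--Szemer\'edi--Gowers lemma \cite{Tao}. A Radon transform has been used in \cite{GLPSWY} for a single inner product, and random positive definite matrices have served as hard instances in \cite{BHSW}.

\subsubsection*{Paper organization}
Section~\ref{sec:upper} introduces the model, constructs the quantizers, and proves the upper bound. The lower bound is established in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists what remains open.

\subsubsection*{Notation}
Logarithms are natural. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_\F$ for the spectral and Frobenius norms. For a positive definite matrix $M$, let $|a|_M\coloneqq(a^\top Ma)^{1/2}$. The space $\Sym^d$ of real symmetric $d\times d$ matrices carries the Frobenius inner product. For $x,y\in\R^d$, we set $x\odot y\coloneqq xy^\top+yx^\top$, so that $\|x\odot y\|_\F\ge\sqrt2\,|x|\,|y|$. Differential entropy and mutual information are denoted by $h(\cdot)$ and $I(\cdot\,;\cdot)$. The standard Gaussian density in any dimension is denoted by $\gamma$. All constants implied by $O(\cdot)$ are absolute.

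\section{Distributed minimization with dynamic quantizers}\label{sec:upper}
This section is devoted to the upper bound. We first fix the communication model and then attach a family of norms to each function. After that, we describe the quantizers and show that they never saturate along an interior-point iteration.

\subsection{Communication model}
Let $\mathcal F_n$ be the set of convex functions $f\colon[0,1]^n\to[-1,1]$ such that $|f(x)-f(x')|\le\max_j|x_j-x'_j|$ for all $x,x'$. For $i=1,2$, the processor $\mathsf P_i$ knows $f_i\in\mathcal F_n$.

In a \emph{deterministic protocol}, the processors send bits to each other. The bits sent so far determine whether the protocol stops and, if not, who sends next. Each bit is a function of the preceding bits and of the input of its sender. The sequence of all bits is the \emph{transcript}. At the end, $\mathsf P_1$ outputs a point $x\in[0,1]^n$ that depends on $f_1$ and the transcript. The protocol \emph{succeeds} if
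\[
f_1(x)+f_2(x)\le\min(f_1+f_2)+\varepsilon .
\]
The pairs $(f_1,f_2)$ that produce a given transcript form a product set. A \emph{randomized protocol} is a deterministic protocol drawn at random, the draw being known to both processors.

\begin{definition}
We denote by $C(n,\varepsilon)$ the least worst-case number of bits of a deterministic protocol that succeeds for all $f_1,f_2\in\mathcal F_n$. The number $C_{\rm r}(n,\varepsilon)$ is defined in the same way for randomized protocols that succeed with probability at least $2/3$ for each pair.
\end{definition}

Clearly $C_{\rm r}(n,\varepsilon)\le C(n,\varepsilon)$. Throughout, $n\ge2$ and $0<\varepsilon\le1/2$.

\subsection{Adapted norms}
Let $K\subset\R^N$ be a nonempty bounded open convex set, and let $\nu\ge1$. A smooth function $\Phi\colon K\to\R$ with positive definite Hessian $H$ is a \emph{$\nu$-barrier} if it tends to infinity at the boundary of $K$ and satisfies
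\[
|D^3\Phi(z)[a,a,a]|\le2|a|_{H(z)}^3,\qquad |\nabla\Phi(z)|_{H(z)^{-1}}^2\le\nu
\]
for all $z\in K$ and $a\in\R^N$. The sum of a $\nu_1$-barrier and a $\nu_2$-barrier is a $(\nu_1+\nu_2)$-barrier on the intersection of their domains. We use the following standard facts; see \cite[Sections~4.1 and 4.2]{Nesterov}.

\begin{lemma}\label{lem:sc}
Let $\Phi$ be a $\nu$-barrier on $K$ and let $z\in K$.
\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item If $r\coloneqq|a|_{H(z)}<1$, then $z+a\in K$ and
\begin{gather*}
(1-r)^2H(z)\preceq H(z+a)\preceq(1-r)^{-2}H(z),\\
|\nabla\Phi(z+a)-\nabla\Phi(z)-H(z)a|_{H(z)^{-1}}\le r^2/(1-r).
\end{gather*}
\item If $z+a\in K$ and $\nabla\Phi(z)^\top a\ge0$, then $|a|_{H(z)}\le3\nu$.
\item If $c\in\R^N$ and $\mu>0$ satisfy $|\nabla\Phi(z)+c/\mu|_{H(z)^{-1}}\le1/20$, then $c^\top z\le\inf_{z'\in K}c^\top z'+2\nu\mu$.
\end{enumerate}
\end{lemma}

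We need a barrier whose Hessian varies slowly in the Frobenius norm, a property called strong self-concordance in \cite{LLV}. The canonical barrier is known to have this property. We recall how it follows from the published results.

\begin{proposition}\label{prop:canonical}
Every nonempty bounded open convex set $K\subset\R^N$ has an $(N+1)$-barrier $\Phi$ such that
\begin{equation}\label{eq:strong}
\big\|H(z)^{-1/2}\,D^3\Phi(z)[a]\,H(z)^{-1/2}\big\|_\F\le2|a|_{H(z)}
\end{equation}
for all $z\in K$ and $a\in\R^N$.
\end{proposition}
\begin{proof}
Consider the open cone in $\R^{N+1}$ generated by $K\times\{1\}$. By results of Cheng and Yau \cite{CY} and Calabi \cite{Calabi}, presented in this form in \cite{Hildebrand,Fox}, the cone carries a smooth convex function $\Psi$ with the following properties. It tends to infinity at the boundary, it satisfies
\[
\log\det\nabla^2\Psi=2\Psi,\qquad \Psi(tz)=\Psi(z)-(N+1)\log t\quad(t>0),
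\]
and the Riemannian metric $\nabla^2\Psi$ has nonpositive Ricci curvature.

Fix $z$, and choose linear coordinates with basis $(e_j)$ in which $\nabla^2\Psi(z)=I$. The homogeneity gives $\nabla\Psi(z)=-z$, $|z|^2=N+1$, and $D^3\Psi(z)[a,a,z]=-2|a|^2$. Differentiating the first identity, we obtain $\sum_\ell D^3\Psi(z)[e_j,e_\ell,e_\ell]=-2z_j$. The formula for the Ricci curvature of a Hessian metric now yields
\[
0\ge4\,\mathrm{Ric}(a,a)=\|D^3\Psi[a]\|_\F^2-\sum_{j,\ell}D^3\Psi[a,a,e_j]\,D^3\Psi[e_j,e_\ell,e_\ell]=\|D^3\Psi[a]\|_\F^2-4|a|^2 .
\]
Let $\Phi$ be the restriction of $\Psi$ to $K\times\{1\}$. Restriction to a subspace increases neither the norm of a linear form nor the Frobenius norm of a bilinear form. Hence $\Phi$ has the required properties.
\end{proof}

Set $N\coloneqq n+2$, $\nu\coloneqq2(N+1)$, and $R\coloneqq6\sqrt N$. For $i=1,2$, define
\[
K_i\coloneqq\{z=(x,s_1,s_2)\in(0,1)^n\times(-3,3)^2: s_i>f_i(x)\}.
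\]
Let $\Phi_i$ be the barrier of Proposition~\ref{prop:canonical} for $K_i$, and let $H_i$ be its Hessian. These objects are known to $\mathsf P_i$. The sum $\Phi\coloneqq\Phi_1+\Phi_2$ is a $\nu$-barrier on $K\coloneqq K_1\cap K_2$ with Hessian $H\coloneqq H_1+H_2$. For $c\coloneqq(0,\dots,0,1,1)^\top$, we have $\inf_{z\in K}c^\top z=\min(f_1+f_2)$.

Each $K_i$ has diameter at most $R$ and contains the open ball of radius $1/2$ around $z^0\coloneqq(1/2,\dots,1/2,2,2)$. Statements a) and b) of Lemma~\ref{lem:sc} therefore give
\begin{equation}\label{eq:Hbounds}
H_i(z)\succeq R^{-2}I\quad(z\in K_i),\qquad H_i(z^0)\preceq36\nu^2I .
\end{equation}

\subsection{Dynamic quantizer with zoom matrix}
Put $\Delta\coloneqq10^{-3}$. At time $k$, both processors know a point $z(k)$, positive definite matrices $M_1(k),M_2(k)$, and vectors $q_1(k),q_2(k)$. We call $M_i(k)$ the \emph{zoom matrix} of $\mathsf P_i$. The vector $q_i(k)$ is the quantized value of $\nabla\Phi_i(z(k))$.

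\subsubsection{Update of the zoom matrix}
Fix a $1/4$-net $\mathcal N$ of the unit sphere of $\R^N$ with at most $9^N$ elements. Every symmetric matrix $E$ satisfies $\|E\|\le2\max_{w\in\mathcal N}|w^\top Ew|$; see \cite[Chapter~4]{Vershynin}.

The processor $\mathsf P_i$ starts from $M=M_i(k-1)$, where $M_i(-1)\coloneqq36\nu^2I$. As long as
\[
E\coloneqq M^{-1/2}H_i(z(k))M^{-1/2}-I
\]
satisfies $\|E\|>\Delta$, it makes a \emph{correction}. This means that it chooses $w\in\mathcal N$ with $|w^\top Ew|\ge\Delta/2$ and sends $w$ together with $\sigma\coloneqq(\Delta/4)\operatorname{sign}(w^\top Ew)$. Both processors then replace $M^{-1}$ by
\[
M^{-1/2}(I-\sigma ww^\top)M^{-1/2}.
\]
One bit announces whether another correction follows. A correction costs $O(N)$ bits.

For positive definite matrices $M$ and $G$, define
\[
V(M,G)\coloneqq\tr(M^{-1}G)-\log\det(M^{-1}G)-N\ge0 .
\]
A correction changes $V(M,H_i(z(k)))$ by
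\begin{equation}\label{eq:decrease}
-\sigma(1+w^\top Ew)-\log(1-\sigma)\le-\sigma w^\top Ew+\sigma^2\le-\Delta^2/16 .
\end{equation}
Hence the corrections stop. The final matrix is $M_i(k)$, and it satisfies
\begin{equation}\label{eq:equiv}
(1-\Delta)M_i(k)\preceq H_i(z(k))\preceq(1+\Delta)M_i(k).
\end{equation}

\subsubsection{Quantization of the gradient}
Fix a map $\mathsf Q\colon\R^N\to\R^N$ with at most $(3/\Delta)^N$ values such that $|\mathsf Q(a)-a|\le\Delta$ whenever $|a|\le1$. For $k\ge1$, set
\[
q_i(k)\coloneqq q_i(k-1)+M_i(k)^{1/2}\,\mathsf Q\Big(M_i(k)^{-1/2}\big(\nabla\Phi_i(z(k))-q_i(k-1)\big)\Big).
\]
Sending the value of $\mathsf Q$ costs $O(N)$ bits. We say that the quantizer \emph{does not saturate} if
\begin{equation}\label{eq:nosat}
|\nabla\Phi_i(z(k))-q_i(k-1)|_{M_i(k)^{-1}}\le1 .
\end{equation}
In this case,
\begin{equation}\label{eq:qerr}
|\nabla\Phi_i(z(k))-q_i(k)|_{M_i(k)^{-1}}\le\Delta .
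\end{equation}
At time $0$, we have $|\nabla\Phi_i(z(0))|_{M_i(0)^{-1}}\le\sqrt\nu$ by \eqref{eq:equiv}. Using a $\Delta$-net of the ball of radius $\sqrt\nu$, the processor $\mathsf P_i$ sends with $O(N\log N)$ bits a vector $q_i(0)$ that satisfies \eqref{eq:qerr}.

\subsection{Convergence under quantization}
The iteration starts at $z(0)\coloneqq z^0$ and is given by
\begin{equation}\label{eq:loop}
z(k+1)\coloneqq z(k)-\big(M_1(k)+M_2(k)\big)^{-1}\big(q_1(k)+q_2(k)+p(k+1)\big).
\end{equation}
The reference vector $p(k)$ follows the usual two stages of path following. Let
\[
\eta\coloneqq1+\frac1{40\sqrt\nu},\qquad p(0)\coloneqq-q_1(0)-q_2(0).
\]
In the first stage, $p(k+1)\coloneqq p(k)/\eta$ as long as $|p(k)|>1/(40R)$. At the first time $k$ with $|p(k)|\le1/(40R)$, we switch to $p(k+1)\coloneqq c/(80R)$. From then on, $p$ is multiplied by $\eta$ at each step. The protocol stops at the first time $k_*$ of the second stage at which $p(k_*)=c/\mu$ with $2\nu\mu\le\varepsilon$, and it outputs the $x$-component of $z(k_*)$. Both processors can evaluate \eqref{eq:loop} without further communication.

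\begin{theorem}\label{thm:upper}
For all $f_1,f_2\in\mathcal F_n$, the above protocol has the following properties at every time $k\le k_*$:
\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item The point $z(k)$ belongs to $K$, the estimate \eqref{eq:qerr} holds for $i=1,2$, and
\begin{equation}\label{eq:center}
|\nabla\Phi(z(k))+p(k)|_{H(z(k))^{-1}}\le1/20 .
\end{equation}
\item Each processor has made $O(N\log N+k\sqrt N)$ corrections up to time $k$.
\end{enumerate}
Consequently, $C(n,\varepsilon)=O(n^2\log(n/\varepsilon))$.
\end{theorem}

\begin{proof}
Proof of statement a).
Whenever \eqref{eq:qerr} holds at time $k$, it follows from \eqref{eq:equiv} and $H\succeq H_i$ that the error $e\coloneqq q_1(k)+q_2(k)-\nabla\Phi(z(k))$ satisfies
\begin{equation}\label{eq:e}
|e|_{H(z(k))^{-1}}\le2\Delta/\sqrt{1-\Delta}\le0.0021 .
\end{equation}
For $k=0$, this implies \eqref{eq:center}.

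Suppose that statement a) holds at a time $k<k_*$. We abbreviate $H=H(z(k))$ and $M=M_1(k)+M_2(k)$. First, we have
\[
|p(k+1)-p(k)|_{H^{-1}}\le1/20 .
\]
At the switching time, this follows from \eqref{eq:Hbounds}. At all other times, it follows from $|p(k)|_{H^{-1}}\le\sqrt\nu+1/20\le2\sqrt\nu$. Thus $b\coloneqq\nabla\Phi(z(k))+p(k+1)$ satisfies $|b|_{H^{-1}}\le0.1$.

The step is $a\coloneqq z(k+1)-z(k)=-M^{-1}(b+e)$. By \eqref{eq:equiv}, the eigenvalues of $H^{1/2}M^{-1}H^{1/2}$ lie in $[1-\Delta,1+\Delta]$. Together with \eqref{eq:e}, this gives
\[
|a|_H\le r\coloneqq0.103,\qquad|Ha+b|_{H^{-1}}\le0.0023 .
\]
Lemma~\ref{lem:sc}.a) shows that $z(k+1)\in K$ and
\[
|\nabla\Phi(z(k+1))+p(k+1)|_{H(z(k+1))^{-1}}\le\frac1{1-r}\Big(0.0023+\frac{r^2}{1-r}\Big)<\frac1{20}.
\]
Since $|a|_{H_i(z(k))}\le r$, the same lemma applies to $\Phi_i$. Using \eqref{eq:equiv} at times $k$ and $k+1$, we obtain
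\[
|\nabla\Phi_i(z(k+1))-q_i(k)|_{M_i(k+1)^{-1}}\le\frac{\sqrt{1+\Delta}}{1-r}\Big(\frac r{1-r}+\frac\Delta{\sqrt{1-\Delta}}\Big)<1 .
\]
Hence \eqref{eq:nosat}, and with it \eqref{eq:qerr}, holds at time $k+1$. This completes the induction.

Proof of statement b).
By \eqref{eq:Hbounds},
\[
V(M_i(-1),H_i(z^0))\le N\log(36\nu^2R^2)=O(N\log N).
\]
We estimate how much $V$ can grow during one step. Let $G(t)\coloneqq H_i(z(k)+ta)$ for $0\le t\le1$. By \eqref{eq:equiv} and Lemma~\ref{lem:sc}.a), the eigenvalues of $G^{1/2}M_i(k)^{-1}G^{1/2}$ lie in $[3/4,5/4]$. Therefore \eqref{eq:strong} yields
\[
\frac d{dt}V(M_i(k),G(t))=\tr\Big(\big(G^{1/2}M_i(k)^{-1}G^{1/2}-I\big)\,G^{-1/2}\dot GG^{-1/2}\Big)\le\frac{\sqrt N}4\cdot\frac{2r}{1-r}\le\sqrt N .
\]
Each step thus increases $V$ by at most $\sqrt N$. Since $V\ge0$, statement b) follows from \eqref{eq:decrease}.

It remains to count the bits. By \eqref{eq:Hbounds} and \eqref{eq:center}, $|p(0)|$ is bounded by a polynomial in $N$. Hence $k_*=O(\sqrt N\log(N/\varepsilon))$. By statement b), there are $O(N\log(N/\varepsilon))$ corrections, and the total number of bits is $O(N^2\log(N/\varepsilon))$. Finally, \eqref{eq:center} and Lemma~\ref{lem:sc}.c) show that the output $x$ satisfies
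\[
f_1(x)+f_2(x)\le c^\top z(k_*)\le\min(f_1+f_2)+\varepsilon .\qedhere
\]
\end{proof}

\begin{remark}
The proof of statement a) follows the induction in \cite[Section~2.3]{Wakaiki}. The bound in statement b) has the same form as the bound on the number of packet dropouts there. In our setting it is not an assumption, but a consequence of \eqref{eq:strong}.
\hspace*{\fill}$\triangle$
\end{remark}

\section{Lower bound for randomized protocols}\label{sec:lower}
Here we show that the protocol of Section~\ref{sec:upper} is optimal up to a constant factor. The result is stated in Section~\ref{sec:statement}. Sections~\ref{sec:entropy} and \ref{sec:radon} contain two lemmas that make no reference to protocols, and Section~\ref{sec:proof} combines them.

\subsection{Optimal number of bits}\label{sec:statement}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c_0>0$ such that
\[
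C_{\rm r}(n,\varepsilon)\ge c_0\,n^2\log(1/\varepsilon)
\]
for all $n\ge2$ and $0<\varepsilon\le n^{-40}$.
\end{theorem}

In this range, $\log(n/\varepsilon)\le2\log(1/\varepsilon)$. Theorems~\ref{thm:upper} and \ref{thm:lower} together show that $C(n,\varepsilon)$ and $C_{\rm r}(n,\varepsilon)$ are both $\Theta(n^2\log(1/\varepsilon))$.

The plan of the proof is as follows. The processors are made to solve a linear system whose matrix $S$ is positive definite and is hidden in the low-order digits of $A+B-X^\top Y-Y^\top X$. Here $\mathsf P_1$ knows $(X,A)$ and $\mathsf P_2$ knows $(Y,B)$. If the transcript is short, then one row of $X$ can be moved in some direction $u$, and the corresponding row of $Y$ in some direction $v$, without changing $S$ or the transcript. The two motions do not commute, and as a result the transcript also remains likely when $S$ is moved in the direction $u\odot v$. Moving $S$ until it becomes singular, we find that the protocol solves systems that have no bounded approximate solution.

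\subsection{Directions in which a row is spread}\label{sec:entropy}
Put $\kappa\coloneqq d^{-1/2}$. With a probability density $\pi$ on $\R^d\times\R^d$ we associate a probability density $\mathcal D[\pi]$ on $\R^d$ as follows. Draw $(w,z)$ from $\pi$, and draw $\phi$ independently and uniformly from $[0,1]$. Let $w'$ be a conditionally independent copy of $w$ given $(\phi,z+\kappa\phi w)$. Then $\mathcal D[\pi]$ is the density of
\[
v\coloneqq(w-w')/d .
\]
This density exists because $w'$ has a conditional density given $(w,z,\phi)$.

\begin{lemma}\label{lem:entropy}
Let $y,w,z$ be independent standard Gaussian vectors in $\R^d$, let $h_0\coloneqq h(y)$, and let $\omega$ be a further random variable. Assume that there are real numbers $h_1,h_2,h_3$ such that
\begin{equation}\label{eq:rot}
h(\tilde y\mid\omega)=h_1,\qquad h(\tilde w\mid\omega,\tilde y)=h_2,\qquad h(\tilde z\mid\omega,\tilde y,\tilde w)=h_3
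\end{equation}
for every triple $(\tilde y,\tilde w,\tilde z)$ obtained from $(y,w,z)$ by a fixed orthogonal $3\times3$ matrix. Let $J$ satisfy $h_1-h_3\le J$ and $h_0-h_3\le dJ$. Given $(\omega,y)$, let $v$ have the density $\mathcal D[\pi]$, where $\pi$ is the conditional density of $(w,z)$. Then:
\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item For all $\Gamma>1$,
\[
\Prob\Big(|v|\le\frac1{\Gamma d}\Big)\le\frac{J+3}{\log\Gamma}.
\]
\item For all $\Gamma>1$, the conditional density $q$ of $y$ given $(\omega,v)$ satisfies
\[
\Prob\Big(q(y)>\Gamma\int_\R q(y+tv)\,dt\Big)\le\frac{3J+4}{\log\Gamma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements concern only the law of $(\omega,y,v)$. We may therefore construct $v$ from the given pair $(w,z)$, taking for $w'$ a conditionally independent copy of $w$ given $(\omega,y,\phi,z+\kappa\phi w)$.

By \eqref{eq:rot}, we have $h(w,z\mid\omega,y)=h_2+h_3$ and
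\[
h(z+\kappa\phi w\mid\omega,y,\phi)\le h_2+\tfrac d2\log(1+\kappa^2)\le h_2+\tfrac12 .
\]
It follows that
\begin{equation}\label{eq:wprime}
h(w'\mid\omega,y,w,z,\phi)=h(w\mid\omega,y,\phi,z+\kappa\phi w)\ge h_3-\tfrac12 .
\end{equation}
Since $(\omega,w')$ has the same law as $(\omega,w)$, we also have $h(w'\mid\omega)=h_1$. Hence
\begin{equation}\label{eq:Lambda}
I(w';y,w,z,\phi\mid\omega)\le\Lambda\coloneqq J+\tfrac12 .
\end{equation}

Proof of statement a).
By \eqref{eq:wprime}, $h(w-w')\ge h_0-dJ-1/2$. Moreover, $\E|w-w'|^2\le4d$. The relative entropy of the law of $w-w'$ with respect to $\gamma$ is therefore
\[
-h(w-w')+h_0-\tfrac d2+\tfrac12\E|w-w'|^2\le d(J+2).
\]
The ball of radius $1/\Gamma$ has Gaussian measure at most $\Gamma^{-d}$. The data processing inequality for the indicator of this ball gives
\[
\Prob(|w-w'|\le1/\Gamma)\,d\log\Gamma\le d(J+2)+\log2,
\]
which implies statement a).

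Proof of statement b).
Let $t$ be uniform on $[0,1]$ and independent of all other variables. Define
\[
e\coloneqq\kappa(w-w'),\qquad z'\coloneqq z+\phi e .
\]
Then $v=\kappa e$ and $z'+\kappa\phi w'=z+\kappa\phi w$. Exchanging $w$ and $w'$, we see that $(\omega,z,e)$ has the same law as $(\omega,z',-e)$. Conditioning on a variable that is independent of $t$ does not decrease the information about $t$. Since $e\ne0$ almost surely, we obtain
\begin{align}
I(t;z-te\mid e,\omega)&=I(t;z'+te\mid e,\omega)\le I(t;z'+te\mid z,e,\omega)\notag\\
&=h(\phi+t\mid z,e,\omega)-h(\phi\mid z,e,\omega)\notag\\
&\le\log2+I(\phi;w'\mid w,z,\omega)\le\log2+\Lambda .\label{eq:zthick}
\end{align}
In the last line, we used that $h(\phi)=0$, that $\phi$ is independent of $(w,z,\omega)$, and \eqref{eq:Lambda}.

We now pass from $z$ to $y$ by means of $s\coloneqq y+\kappa z$. By \eqref{eq:rot} and \eqref{eq:Lambda},
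\begin{align}
I(s;z\mid e,\omega)&\le I(s;z,w,w'\mid\omega)=h(s\mid\omega)-h(y\mid z,w,w',\omega)\notag\\
&\le(h_1+\tfrac12)-(h_3-\Lambda)\le2\Lambda .\label{eq:sum}
\end{align}
Since $s-(y+tv)=\kappa(z-te)$, the chain rule together with \eqref{eq:zthick} and \eqref{eq:sum} yields
\begin{align}
I(t;y+tv\mid v,\omega)&\le I(t;z-te\mid s,e,\omega)\le I(t,s;z-te\mid e,\omega)\notag\\
&=I(t;z-te\mid e,\omega)+I(s;z\mid e,\omega)\le\log2+3\Lambda .\label{eq:ythick}
\end{align}

Define $\tilde q(y)\coloneqq\int_{-1}^1q(y+t'v)\,dt'$. The conditional density of $y+tv$ given $(\omega,v)$, evaluated at $y+tv$, is at most $\tilde q(y)$. Hence \eqref{eq:ythick} implies that $\E\log(q(y)/\tilde q(y))\le\log2+3\Lambda$. On the other hand, $\E[\tilde q(y)/q(y)]\le2$, so that $\E\log^+(\tilde q(y)/q(y))\le\log3$ by Jensen's inequality. Thus
\[
\E\log^+\frac{q(y)}{\tilde q(y)}\le\log6+3\Lambda\le3J+4,
\]
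and Markov's inequality gives statement b).
\end{proof}

\subsection{Smoothing along a commutator}\label{sec:radon}
Let $F,G\colon\R^d\times\Sym^d\to[0,\infty)$ be Borel functions. For $\Sigma\in\Sym^d$, define
\begin{equation}\label{eq:rho}
\rho(\Sigma)\coloneqq\int F(x,\alpha)\,G(y,\beta)\,dx\,d\alpha\,dy,\qquad\text{where }\beta\coloneqq\Sigma-\alpha+x\odot y .
\end{equation}
If $0<\rho(\Sigma)<\infty$, then the normalized integrand defines a probability measure $\Prob_\Sigma$. For nonzero $u,v\in\R^d$, set
\begin{equation}\label{eq:lambda}
\lambda_1\coloneqq\frac{F(x,\alpha)}{\int_\R F(x+su,\alpha+s\,u\odot y)\,ds},\qquad
\lambda_2\coloneqq\frac{G(y,\beta)}{\int_\R G(y+tv,\beta+t\,x\odot v)\,dt}.
\end{equation}
The next lemma says that bounds on $\lambda_1$ and $\lambda_2$ prevent $\rho$ from dropping quickly in the direction $u\odot v$.

\begin{lemma}\label{lem:radon}
If $0<\rho(\Sigma)<\infty$, then for all $\Gamma>0$ and $\sigma\in\R$,
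\[
\rho(\Sigma+\sigma\,u\odot v)\ge\rho(\Sigma)\Big(\Prob_\Sigma(\lambda_1\le\Gamma,\ \lambda_2\le\Gamma)-28\,\Gamma\sqrt{|\sigma|}\Big).
\]
\end{lemma}

\begin{proof}
We treat functions on the plane in the first two steps and reduce the lemma to this case in the third.

\emph{Step 1:}
For Borel functions $f,g\colon\R^2\to[0,\infty)$, define
\[
\mathcal I_\sigma(f,g)\coloneqq\int_{\R^3}f(s,a)\,g(t,st-a+\sigma)\,ds\,dt\,da .
\]
Suppose first that $f$ and $g$ are bounded and have compact support. Let $\hat f$ and $\hat g$ be their Fourier transforms in the second variable. Then
\[
\mathcal I_\sigma(f,g)-\mathcal I_0(f,g)=\int_\R(e^{2\pi i\xi\sigma}-1)\int_{\R^2}\hat f(s,\xi)\,\hat g(t,\xi)\,e^{2\pi i\xi st}\,ds\,dt\,d\xi .
\]
By Plancherel's theorem, the inner integral has modulus at most $|\xi|^{-1/2}\|\hat f(\cdot,\xi)\|_2\|\hat g(\cdot,\xi)\|_2$. Moreover, $|e^{2\pi i\xi\sigma}-1|\le4|\xi\sigma|^{1/2}$. The Cauchy--Schwarz inequality in $\xi$ gives
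\begin{equation}\label{eq:L2}
\mathcal I_\sigma(f,g)\ge\mathcal I_0(f,g)-4\sqrt{|\sigma|}\,\|f\|_2\|g\|_2 .
\end{equation}
By monotone convergence, \eqref{eq:L2} holds for all nonnegative $f,g\in L^2(\R^2)$.

\emph{Step 2:}
Now assume only that $\mathcal I\coloneqq\mathcal I_0(f,g)<\infty$. Let $m$ be the measure on $\R^3$ with density $f(s,a)g(t,b)$, where $b\coloneqq st-a$. Define
\[
\bar g(s,a)\coloneqq\int_\R g(t',st'-a)\,dt',\qquad\bar f(t,b)\coloneqq\int_\R f(s',s't-b)\,ds'.
\]
Both are positive and finite $m$-almost everywhere. We claim that
\begin{equation}\label{eq:plane}
\mathcal I_\sigma(f,g)\ge m\big(f(s,a)\le\Gamma\bar f(t,b),\ g(t,b)\le\Gamma\bar g(s,a)\big)-28\,\Gamma\sqrt{|\sigma|}\,\mathcal I .
\end{equation}

For $i,j\in\mathbb Z$, let $f_i$ be the restriction of $f$ to the set where $2^i\le f/\bar g<2^{i+1}$, and let $g_j$ be the restriction of $g$ to the set where $2^j\le g/\bar f<2^{j+1}$. The numbers $m_i\coloneqq\int f_i\bar g$ and $m'_j\coloneqq\int g_j\bar f$ satisfy
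\[
\sum_im_i\le\mathcal I,\quad\sum_jm_j'\le\mathcal I,\quad\|f_i\|_2^2\le2^{i+1}m_i,\quad\|g_j\|_2^2\le2^{j+1}m'_j .
\]
We sum \eqref{eq:L2} over all pairs $(f_i,g_j)$ with $2^{i+j}\le\Gamma^2$. The sum of the terms $\mathcal I_\sigma(f_i,g_j)$ is at most $\mathcal I_\sigma(f,g)$. On the set that appears in \eqref{eq:plane}, we have $(f/\bar g)(g/\bar f)\le\Gamma^2$. Hence the sum of the terms $\mathcal I_0(f_i,g_j)$ is at least the $m$-measure of that set. Finally,
\[
\sum_{2^{i+j}\le\Gamma^2}\|f_i\|_2\|g_j\|_2\le2\sum_{2^l\le\Gamma^2}2^{l/2}\sum_{i+j=l}\sqrt{m_im'_j}\le\frac{2\Gamma\,\mathcal I}{1-2^{-1/2}}\le7\,\Gamma\,\mathcal I .
\]
This proves \eqref{eq:plane}.

\emph{Step 3:}
Let $D\coloneqq u\odot v$. In \eqref{eq:rho}, we substitute
\[
x=x^0+su,\qquad y=y^0+tv,\qquad\alpha=\alpha^0+aD+x\odot y^0,
\]
where $x^0\perp u$, $y^0\perp v$, and $\alpha^0\perp D$. The Jacobian is constant, and
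\[
\beta=\Sigma-\alpha^0+t\,x^0\odot v+(st-a)D .
\]
For fixed $(x^0,y^0,\alpha^0)$, put
\begin{align*}
f(s,a)&\coloneqq F\big(x^0+su,\ \alpha^0+aD+(x^0+su)\odot y^0\big),\\
g(t,b)&\coloneqq G\big(y^0+tv,\ \Sigma-\alpha^0+t\,x^0\odot v+bD\big).
\end{align*}
Up to the Jacobian, $\rho(\Sigma+\sigma D)$ is the integral of $\mathcal I_\sigma(f,g)$ over $(x^0,y^0,\alpha^0)$. Moreover, $\lambda_1=f(s,a)/\bar f(t,b)$ and $\lambda_2=g(t,b)/\bar g(s,a)$. Integrating \eqref{eq:plane} over $(x^0,y^0,\alpha^0)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:proof}
Take $f_1=0$ and $f_2(x)=|x_1-a|$, where $a$ is uniform on a $3\varepsilon$-separated set of at least $1/(3\varepsilon)$ points in $[0,1]$. A protocol with $b$ bits succeeds on these inputs with probability at most $3\varepsilon2^b$. This proves the theorem for bounded $n$. From now on, we assume that $n$ exceeds a sufficiently large absolute constant.

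Set
\[
d\coloneqq\lfloor n/4\rfloor,\qquad\delta\coloneqq d^{-16},\qquad\theta\coloneqq6d^{32}\varepsilon,\qquad L\coloneqq\log(1/\theta).
\]
Then $\theta\le\varepsilon^{1/5}\le n^{-8}$, and hence $L\ge\frac15\log(1/\varepsilon)\ge8\log n$. It suffices to derive a contradiction from the assumption that
\begin{equation}\label{eq:short}
C_{\rm r}(n,\varepsilon)\le10^{-6}d^2L .
\end{equation}
We do so in five steps.

\emph{Step 1: The instances.}
Let
\[
\mathcal K\coloneqq\{S\in\Sym^d:S\succeq0,\ \tr S\le1\}.
\]
This convex body has Frobenius diameter at most $\sqrt2$. For $a<1/d$, the set of matrices with $S\succeq aI$ and $\tr S\le1$ is $aI+(1-da)\mathcal K$. Therefore
\begin{equation}\label{eq:vol}
\vol\{S\in\Sym^d:S\succeq aI,\ \tr S\le1\}=(1-da)^{d(d+1)/2}\vol\mathcal K .
\end{equation}

We draw the following objects independently. The matrices $X,Y\in\R^{d\times d}$ and the vector $r\in\R^d$ are standard Gaussian. The matrix $A\in\Sym^d$ has independent centered Gaussian entries of variance $4d$ on and above the diagonal, and we denote its density by $\gamma_A$. The matrix $S$ is uniform on $\mathcal K$. We then put
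\begin{equation}\label{eq:B}
B\coloneqq\theta S-A+X^\top Y+Y^\top X=\theta S-A+\sum_{j=1}^dx_j\odot y_j,
\end{equation}
where $x_j^\top$ and $y_j^\top$ are the rows of $X$ and $Y$. The vector $r$ is public, $\mathsf P_1$ receives $(X,A)$, and $\mathsf P_2$ receives $(Y,B)$.

For $\xi=(\xi_0,\xi_1,\xi_2,\xi_3)\in[-d^{11},d^{11}]^{4d}$, define the convex functions
\begin{align*}
\varphi_1(\xi)&\coloneqq|\xi_1-X\xi_0|+|A\xi_0-X^\top\xi_2+\xi_3-\theta r|,\\
\varphi_2(\xi)&\coloneqq|\xi_2-Y\xi_0|+|\xi_3-B\xi_0+Y^\top\xi_1| .
\end{align*}
Call the input of $\mathsf P_1$ \emph{regular} if $\|X\|,\|A\|,|r|\le d^2$, and that of $\mathsf P_2$ regular if $\|Y\|,\|B\|\le d^2$. We identify the above cube affinely with the first $4d$ coordinates of $[0,1]^n$. For a regular input, $\varphi_i$ is $4d^2$-Lipschitz in the Euclidean norm and $\varphi_i(0)\le d^2$. Hence $f_i\coloneqq d^{-14}\varphi_i$ belongs to $\mathcal F_n$. For an input that is not regular, we set $f_i\coloneqq0$.

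By Markov's inequality for the squared Frobenius norms and by \eqref{eq:vol}, with probability $1-O(1/d)$ both inputs are regular and $S\succeq d^{-4}I$. In this case, $\varphi_1$ and $\varphi_2$ vanish at the point
\[
\xi_0=S^{-1}r,\quad\xi_1=X\xi_0,\quad\xi_2=Y\xi_0,\quad\xi_3=B\xi_0-Y^\top\xi_1,
\]
which lies in the cube.

The processors act as follows. They draw a public Haar-distributed orthogonal matrix $U$ and form $f_1,f_2$ with $UX,UY$ in place of $X,Y$. This changes neither \eqref{eq:B} nor the law of the inputs. Each replaces its function by a nearest element of a fixed finite $\varepsilon/4$-net of $\mathcal F_n$ in the supremum norm, which ensures that everything below is measurable. They run the protocol given by \eqref{eq:short}. Then $\mathsf P_1$ rounds each coordinate of the output with error at most $\varepsilon/2$ and sends the result. If the protocol succeeds, then the rounded point minimizes $f_1+f_2$ with accuracy $3\varepsilon$. Finally, each $\mathsf P_i$ sends one bit that says whether its input is regular and $f_i\le3\varepsilon$ at the rounded point.

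Let $T$ be the whole transcript. We say that $T$ \emph{accepts} if both final bits are positive. Let $Z$ consist of $r$, $U$, and the random choice of the protocol. For large $n$, we have
\begin{equation}\label{eq:accept}
\Prob(T\text{ accepts})\ge0.6,
\end{equation}
and the length of $T$ is at most $\bar c-d^2$, where $\bar c\coloneqq10^{-5}d^2L$.

The same experiment can be run with any fixed $S'\in\Sym^d$ in place of $S$ in \eqref{eq:B}. Denote its acceptance probability by $\mathsf a(S')$. We have the identity
\begin{align*}
\theta(S'\xi_0-r)={}&(A\xi_0-X^\top\xi_2+\xi_3-\theta r)+X^\top(\xi_2-Y\xi_0)\\
&-(\xi_3-B\xi_0+Y^\top\xi_1)+Y^\top(\xi_1-X\xi_0),
\end{align*}
and likewise for $UX,UY$. Acceptance thus implies that $|S'\xi_0-r|\le6d^{16}\varepsilon/\theta=\delta$ for some $\xi_0$ with $|\xi_0|\le d^{12}-1$. If $S'$ has a unit eigenvector $e$ with eigenvalue in $[-\delta,0]$, then this forces $|e^\top r|\le\delta d^{12}=d^{-4}$. Hence
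\begin{equation}\label{eq:sound}
\mathsf a(S')\le d^{-4}\quad\text{for all }S'\in\mathcal K'\coloneqq\{S'\in\Sym^d:-\delta\le\lambda_{\min}(S')\le0,\ \tr S'\le1\}.
\end{equation}

\emph{Step 2: Choice of a row.}
Let $W\coloneqq(X,A,S,Z,T)$ and $W'\coloneqq(Y,B,S,Z,T)$. Since $Y$ is independent of $(X,A,S,Z)$, we have $I(Y;W)\le\bar c$. The entries of $B-\theta S$ have variance at most $8d$, so that
\[
I(X;Y,B,S,Z)\le h(B-\theta S)-h(A)\le\frac{d(d+1)}4\log2\le d^2 .
\]
Thus $I(X;W')\le\bar c$ as well. With $h_0\coloneqq h(y_1)$, define
\[
\psi_j\coloneqq h_0-h(y_j\mid W,y_{<j}),\qquad\psi'_j\coloneqq h_0-h(x_j\mid W',x_{>j}).
\]
These numbers are nonnegative. By the chain rule, each of the two sequences has sum at most $\bar c$.

Let $U_0$ be a fixed orthogonal matrix. The substitution $(X,Y,U)\mapsto(U_0X,U_0Y,UU_0^\top)$ preserves the joint law, leaves $B$ and $T$ unchanged, and does not change the $\sigma$-algebras generated by $W$ and $W'$. Consequently,
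\begin{equation}\label{eq:inv}
\text{$\psi_j$ and $\psi'_j$ keep their values when the rows of $U_0Y$ and $U_0X$ are used.}
\end{equation}
Applying this to transpositions and using that conditioning reduces entropy, we see that $\psi_j$ is nondecreasing and $\psi'_j$ is nonincreasing in $j$. It follows that $\psi_j\le5\bar c/d$ for $j\le3d/4+2$ and $\psi'_j\le5\bar c/d$ for $j\ge d/4-2$.

The sum of $(\psi_{k+2}-\psi_k)+(\psi'_{k-2}-\psi'_k)$ over the integers $k\in[d/4,3d/4]$ telescopes and is at most $20\bar c/d$. There are at least $0.4d$ such integers. We can therefore fix one of them such that
\begin{equation}\label{eq:k}
\psi_{k+2}-\psi_k\le J,\quad\psi'_{k-2}-\psi'_k\le J,\quad\psi_{k+2}\le dJ,\quad\psi'_{k-2}\le dJ,
\end{equation}
where $J\coloneqq50\bar c/d^2=5\cdot10^{-4}L$.

\emph{Step 3: Product structure.}
Put $x\coloneqq x_k$, $y\coloneqq y_k$, and
\[
\tau\coloneqq(y_{<k},x_{>k}),\qquad\alpha\coloneqq A-\sum_{j<k}x_j\odot y_j,\qquad\beta\coloneqq B-\sum_{j>k}x_j\odot y_j .
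\]
Given $\tau$, the pair $(x,\alpha)$ depends only on the input of $\mathsf P_1$, and $(y,\beta)$ only on that of $\mathsf P_2$. The relation \eqref{eq:B} becomes $\beta=\theta S-\alpha+x\odot y$.

Fix values of $Z$, $\tau$, and $T$. The indicator function of the inputs that produce this transcript is a product $\chi_1(X,A)\chi_2(Y,B)$. Expressing $A$ and $B$ through $\alpha$ and $\beta$, we define
\begin{align*}
F_0(x,\alpha)&\coloneqq\gamma(x)\int\gamma(x_{<k})\,\gamma_A(A)\,\chi_1(X,A)\,dx_{<k},\\
G_0(y,\beta)&\coloneqq\gamma(y)\int\gamma(y_{>k})\,\chi_2(Y,B)\,dy_{>k}.
\end{align*}
Let $\pi_{x,\alpha}$ be the marginal density of $(x_{k-1},x_{k-2})$ under the first integrand, normalized to a probability density. Define $\pi'_{y,\beta}$ in the same way for $(y_{k+1},y_{k+2})$ and the second integrand. When an integral vanishes, we use $\gamma$ instead. None of these functions depends on $S$.

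Given all variables introduced so far, draw $u$ from $\mathcal D[\pi_{x,\alpha}]$ and, independently, $v$ from $\mathcal D[\pi'_{y,\beta}]$. We call $\ell\coloneqq(Z,\tau,T,u,v)$ the \emph{label}. Let $\rho_\ell$ be the function \eqref{eq:rho} for
\[
F(x,\alpha)\coloneqq F_0(x,\alpha)\,\mathcal D[\pi_{x,\alpha}](u),\qquad G(y,\beta)\coloneqq G_0(y,\beta)\,\mathcal D[\pi'_{y,\beta}](v).
\]
Let $d\ell$ be the product of the law of $(Z,\tau)$, the counting measure on transcripts, and the Lebesgue measure in $(u,v)$. In the experiment with a fixed matrix $S'$, the integrand of $\rho_\ell(\theta S')$ is the joint density of $(\ell,x,\alpha,y)$. In particular, $\rho_\ell(\theta S')$ is the density of the label, and
\begin{equation}\label{eq:total}
\int_{\{T\text{ accepts}\}}\rho_\ell(\theta S')\,d\ell=\mathsf a(S')\quad\text{for all }S'\in\Sym^d .
\end{equation}
In the original experiment, the conditional law of $(x,\alpha,y)$ given $(\ell,S)$ is the measure $\Prob_{\theta S}$ of Section~\ref{sec:radon}.

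\emph{Step 4: Most labels are spread.}
Let $\omega\coloneqq(W,y_{<k})$. The conditional density of $(y_{k+1},y_{k+2})$ given $(\omega,y)$ is $\pi'_{y,\beta}$. By \eqref{eq:inv} and \eqref{eq:k}, Lemma~\ref{lem:entropy} applies to $(y_k,y_{k+1},y_{k+2})$, $\omega$, and $v$. The variables $x$, $\alpha$, and $S$ are determined by $\omega$, and the conditional density of $y$ given $(\omega,v)$ is proportional to $G(y,\theta S-\alpha+x\odot y)$. Hence the event in Lemma~\ref{lem:entropy}.b) is $\{\lambda_2>\Gamma\}$, with $\lambda_2$ as in \eqref{eq:lambda}.

In the same way, let $\omega'\coloneqq(W',x_{>k})$, which determines $y$, $\beta$, and $S$. The conditional density of $(x_{k-1},x_{k-2})$ given $(\omega',x)$ is $\pi_{x,\alpha}$, and that of $x$ given $(\omega',u)$ is proportional to $F(x,\theta S-\beta+x\odot y)$. Lemma~\ref{lem:entropy} for $(x_k,x_{k-1},x_{k-2})$, $\omega'$, and $u$ therefore controls $|u|$ and $\lambda_1$.

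Take $\Gamma\coloneqq\theta^{-1/8}$. The four exceptional events given by the two applications of the lemma have total probability at most $16(4J+7)/L\le0.1$. Let $\mathcal G$ be the set of labels for which $T$ accepts and $|u|,|v|>1/(\Gamma d)$. By \eqref{eq:accept},
\begin{equation}\label{eq:good}
\Prob(\ell\in\mathcal G,\ \lambda_1\le\Gamma,\ \lambda_2\le\Gamma)\ge0.5 .
\end{equation}

\emph{Step 5: Moving to singular matrices.}
For $\ell\in\mathcal G$, let $D_\ell\coloneqq\pm\,u\odot v/\|u\odot v\|_\F$, where the sign is chosen so that $\tr D_\ell\le0$. For $S\in\mathcal K$, let $S_\ell$ be the last point of $\mathcal K$ on the ray $\{S+sD_\ell:s\ge0\}$. If $0<s\le\delta$, then $S_\ell+sD_\ell$ lies outside $\mathcal K$ and has trace at most $1$, so it is not positive semidefinite. Its eigenvalues are at least $-\delta$. Thus
\begin{equation}\label{eq:exit}
S_\ell+sD_\ell\in\mathcal K'\quad\text{for }0<s\le\delta .
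\end{equation}
We estimate
\[
\mathcal E\coloneqq\frac1{\delta\vol\mathcal K}\int_{\mathcal G}\int_{\mathcal K}\int_0^\delta\rho_\ell\big(\theta(S_\ell+sD_\ell)\big)\,ds\,dS\,d\ell
\]
from below and from above.

Since $\|S_\ell+sD_\ell-S\|_\F\le2$, we can write $\theta(S_\ell+sD_\ell)=\theta S+\sigma\,u\odot v$ with $|\sigma|\le2\theta\Gamma^2d^2$. Then
\[
28\,\Gamma\sqrt{|\sigma|}\le40\,d\,\theta^{1/4}\le0.1 .
\]
We apply Lemma~\ref{lem:radon} with $\Sigma=\theta S$. The pair $(\ell,S)$ has the density $\rho_\ell(\theta S)/\vol\mathcal K$ for $S\in\mathcal K$, and so \eqref{eq:good} gives
\[
\mathcal E\ge0.5-0.1=0.4 .
\]

For the upper estimate, fix $\ell$ and decompose $\mathcal K$ into chords parallel to $D_\ell$. Each chord has length at most $\sqrt2$, and $S_\ell$ is constant along it. By \eqref{eq:exit} and Fubini's theorem,
\[
\int_{\mathcal K}\int_0^\delta\rho_\ell\big(\theta(S_\ell+sD_\ell)\big)\,ds\,dS\le\sqrt2\int_{\mathcal K'}\rho_\ell(\theta S')\,dS'.
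\]
By \eqref{eq:vol}, $\vol\mathcal K'\le(e^{d^3\delta}-1)\vol\mathcal K\le2d^3\delta\vol\mathcal K$. Integrating over $\ell$ and using \eqref{eq:total} and \eqref{eq:sound}, we arrive at
\[
\mathcal E\le\frac{\sqrt2}{\delta\vol\mathcal K}\int_{\mathcal K'}\mathsf a(S')\,dS'\le\frac3d .
\]
For large $n$, the two estimates contradict each other. Hence \eqref{eq:short} is false, and the theorem is proved.
\hspace*{\fill}$\blacksquare$

\begin{remark}
Each function used in the proof is a sum of two norms of affine maps, and the sum $f_1+f_2$ has minimum zero with high probability. An approximate minimizer of such a pair can be verified with $O(n\log(1/\varepsilon))$ bits. The additional factor $n$ is therefore the price of finding a solution rather than describing or checking it.
\hspace*{\fill}$\triangle$
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}
We have determined the two-party communication complexity of convex Lipschitz optimization up to a constant factor for $\varepsilon\le n^{-40}$. Dynamic quantizers with zoom matrices remove the second logarithm from the bound of Tsitsiklis and Luo, and no protocol can remove the factor $n^2$. We have not optimized the exponent $40$ or the constants, and our results do not determine the complexity for larger $\varepsilon$. The protocol uses the free local computation of the model, since it evaluates canonical barriers. It remains open whether the same number of bits can be achieved with polynomial-time local computation, and how the complexity depends on the number of processors.

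\end{document}
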